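\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{alg}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\argmin}{argmin}

\title{The Optimal Number of Re-weighted Least Squares Steps\\ for $\ell_1$-Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

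\begin{abstract}
Iteratively Re-weighted Least Squares (IRLS) and interior point methods both minimize the $\ell_1$-norm over an affine subspace of $\R^N$ by solving a sequence of weighted least squares problems. We determine how many such problems must be solved when the weights may be chosen by any deterministic rule. For relative accuracy $\e$ the answer is
\[
\min\{(N/\e)^{1/3},\ N^{1/2}\},
\]
up to a power of $\log(N/\e)$. The lower bound shows that the factor $\sqrt N$ in the classical estimate for interior point methods cannot be lowered by any deterministic method that sees the constraints only through weighted least squares solutions. The upper bound comes from a new algorithm, which improves the previous estimate $N^{1/3}\e^{-2/3}$. We also prove that order $N^{1/3}$ steps are needed to recover a sparse vector, even to relative error $1/2$, under the Null Space Property with an arbitrarily small constant. Hence no deterministic re-weighting rule has a dimension-free global rate of convergence under that hypothesis.
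\end{abstract}

\section{Introduction}

Consider an underdetermined system $\Phi z=y$, where $\Phi$ is a real $m\times N$ matrix of rank $m$. We write $\cF$ for its set of solutions and $\cN$ for the null space of $\Phi$. The problem
\begin{equation}\label{l1}
\opt:=\min_{z\in\cF}\|z\|_1
\end{equation}
is the standard way to look for a sparse solution. It is also the general form of regression by least absolute deviations. Many algorithms for \eqref{l1} spend almost all of their effort on one operation: given a weight $w\in(0,\infty)^N$ and a center $c\in\R^N$, compute
\begin{equation}\label{step}
z(w,c):=\argmin_{z\in\cF}\ \sum_{j=1}^N w_j(z_j-c_j)^2 .
\end{equation}
We call one evaluation of \eqref{step} a \emph{step}. In Iteratively Re-weighted Least Squares (IRLS), one takes $c=0$ and derives each weight from the previous solution. A Newton step of an interior point method is also of the form \eqref{step}; see \S\ref{sec:ls}.

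The convergence theory of IRLS for sparse recovery is due to Daubechies, DeVore, Fornasier and G\"unt\"urk \cite{DDFG}. They assume the \emph{Null Space Property} (NSP) of order $K$ with constant $\gamma<1$:
\begin{equation}\label{nsp}
\|\eta_J\|_1\le\gamma\|\eta_{J^c}\|_1\qquad\text{for all }\eta\in\cN\text{ and }\#J\le K .
\end{equation}
Their iteration converges to any sufficiently sparse solution. For small $\gamma$ it does so at a linear rate independent of $N$, once it is close to the limit. They leave open how long it takes to get close, and they point out that the weights could be chosen in other ways. K\"ummerle, Mayrink Verdun and St\"oger \cite{KMS} proved a global linear rate for a variant, with a contraction factor of the form $1-c/N$. Peng, K\"ummerle and Vidal \cite{PKV} obtained a result of the same kind for robust regression, and asked whether its dependence on the dimension can be reduced. The recent dimension-free rate for nuclear norm IRLS in \cite{KMaS} is again local.

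For general $\Phi$ there are two kinds of upper bounds. Path-following methods, beginning with Renegar \cite{Ren}, reach relative accuracy $\e$ in $O(\sqrt N\log(N/\e))$ steps. For moderate accuracy, the multiplicative weights technique of Christiano, Kelner, M\k{a}dry, Spielman and Teng \cite{CKMST} replaces $\sqrt N$ by $N^{1/3}$. Up to logarithms, Ene and Vladu \cite{EV} need $N^{1/3}\e^{-2/3}+\e^{-2}$ steps for $\ell_1$- or $\ell_\infty$-minimization, and Carmon et al.\ \cite{Ball} need $N^{1/3}\e^{-2/3}$ for the latter.

The lower bounds that we know of concern particular families of methods, or other operations. Todd and Ye \cite{TY} proved a bound of order $N^{1/3}$ for a class of primal-dual methods. Deza, Nematollahi and Terlaky \cite{DNT} showed that following the central path can take nearly $\sqrt N$ iterations. These results leave room for a method that chooses its weights on a different principle. The lower bound in \cite{Ball} is for minimization of a general convex function over small balls. Closest in spirit to our work is that of Kornowski and Shamir \cite{KS}, who bound the number of matrix-vector products that a deterministic algorithm needs to find a separating hyperplane. For margin $N^{-1/2}$ their bound also has exponent $1/3$, but their queries do not include solving a re-weighted system.

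Here we allow every deterministic way of choosing the weights.

\begin{definition}\label{scheme}
A \emph{re-weighting scheme} with $T$ steps chooses pairs $(w^n,c^n)$, $n=1,\dots,T$, and is told $z(w^n,c^n)$ after each choice. It then outputs a vector. Each choice, and the output, is an arbitrary function of the answers received so far. The scheme may know $N$, $m$, the required accuracy, the sparsity and the NSP parameters. It has no other access to $\Phi$ and $y$.
\end{definition}

There is no restriction on the size of the weights, on memory, or on the computation between steps. Let $T(N,\e)$ be the least number of steps with which a scheme can produce, for every system with $N$ unknowns, a vector $z\in\cF$ with $\|z\|_1\le(1+\e)\opt$. Our main result (Theorems \ref{lower} and \ref{upper}, with Remark \ref{ipm}) is that for all $N\ge2$ and $0<\e\le1/2$,
\begin{equation}\label{main}
10^{-3}\min\Big\{\Big(\frac N\e\Big)^{1/3},\sqrt N\Big\}
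\ \le\ T(N,\e)\ \le\
C\min\Big\{\Big(\frac N\e\Big)^{1/3}\log^5\frac N\e,\ \sqrt N\log\frac N\e\Big\},
\end{equation}
where $C$ is an absolute constant. Only the last expression on the right is classical. Thus order $\sqrt N$ steps are necessary already for $\e=N^{-1/2}$. From there down to any inverse polynomial accuracy, path-following is optimal within a factor $O(\log N)$. For larger $\e$ the correct dependence on the accuracy is $\e^{-1/3}$. The scheme that attains it uses only $O(N)$ arithmetic operations and elementary function evaluations between steps.

A second result (Theorem \ref{sparse}) concerns the setting of \cite{DDFG}. Suppose that $\Phi$ has the NSP of order proportional to $N$, with a constant as small as we please, and that the solution has $O(N^{1/3})$ nonzero entries. Every scheme still needs order $N^{1/3}$ steps, in the worst case, to bring the relative error below $1/2$. The long initial phase allowed by the existing global estimates therefore cannot be eliminated by a better rule or a better analysis.

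The lower bounds use a resisting oracle in the sense of Nemirovski and Yudin \cite{NY}: the space $\cF$ is built while the scheme runs. We keep a candidate solution of small norm, together with a candidate dual certificate which says that no such solution exists. Both remain consistent with all answers. To survive a step, the two candidates must move, and the product of their displacements must be large. One displacement is measured with the weight $w$ and the other with $1/w$. If the first is placed where $w$ is above its median and the second where it is below, the weight drops out of the product. This is why the argument applies to all weights at once.

The paper is organized as follows. Section \ref{sec:ls} recalls the optimality conditions and relates \eqref{step} to interior point methods. Section \ref{sec:prelim} contains three lemmas used to answer the steps. The lower bound in \eqref{main} is proved in \S\ref{sec:lower}, and its counterpart for sparse recovery in \S\ref{sec:sparse}. In \S\ref{sec:upper} we construct the matching scheme. We end with the limits of these results.

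\section{Weighted $\ell_2$-minimizers and duality}\label{sec:ls}

We write $\|\cdot\|$ for the Euclidean norm, $\ip ab_w:=\sum_jw_ja_jb_j$, $\|a\|_w^2:=\ip aa_w$, and $\one:=(1,\dots,1)$. Products, quotients and inequalities of vectors are coordinatewise. A point $z\in\cF$ equals $z(w,c)$ exactly when
\begin{equation}\label{orth}
\ip{c-z}{\eta}_w=0\qquad\text{for all }\eta\in\cN .
\end{equation}
Let $z^0:=z(\one,0)$, so that $\|z^0\|\le\opt$. For $\lambda\in\cN^\perp$ the function $\ip\lambda\cdot$ is constant on $\cF$, with value $\val(\lambda):=\ip\lambda{z^0}$. If also $\|\lambda\|_\infty\le1$, then $\val(\lambda)\le\opt$.

\begin{lemma}\label{dualstep}
Once $z^0$ is known, one step suffices to minimize over $\cN^\perp$ any quadratic with a positive diagonal Hessian.
\end{lemma}

\begin{proof}
Write the quadratic as $\frac12\sum_j\lambda_j^2/w_j-\ip b\lambda$. Put $z:=z(w,b+z^0)$ and $\lambda:=w(b+z^0-z)$. Then $\lambda\in\cN^\perp$ by \eqref{orth}, and the gradient $\lambda/w-b=z^0-z$ lies in $\cN$.
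\end{proof}

To write \eqref{l1} as a linear program, set
\[
X:=\{x=(x^+,x^-)\in\R^{2N}:\ x^+-x^-\in\cF\},\qquad s(\lambda):=(\one-\lambda,\one+\lambda)\in\R^{2N}.
\]
Then $\opt$ is the minimum of $\sum_jx_j$ over nonnegative $x\in X$. For all $x\in X$ and $\lambda\in\cN^\perp$,
\begin{equation}\label{gap}
\ip x{s(\lambda)}=\sum_jx_j-\val(\lambda).
\end{equation}

\begin{remark}\label{ipm}
The Newton equations of an interior point method for this program have the form
\[
\Delta x+D(-\Delta\lambda,\Delta\lambda)=r,\qquad \Delta x^+-\Delta x^-\in\cN,\qquad\Delta\lambda\in\cN^\perp,
\]
with $D=(D^+,D^-)>0$. Eliminating $\Delta x$ gives $(D^++D^-)\Delta\lambda+r^+-r^-\in\cN$, which Lemma \ref{dualstep} solves in one step. So every deterministic method that uses the constraints only through such equations is a re-weighting scheme, whatever its choice of $D$, $r$ and step length.

In particular, take $\lambda=0$ and $x=(z^0_+,z^0_-)+10\|z^0\|\one$, where $z^0_\pm$ are the positive and negative parts of $z^0\ne0$. The vector $xs(\lambda)$ is within Euclidean distance $\mu/10$ of $\mu\one$, where $\mu$ is its mean, and the gap \eqref{gap} is $O(N\opt)$. From such a point the short-step method multiplies the gap by $1-0.4/\sqrt{2N}$ per step \cite[Chapter 5]{Wri}. This gives $T(N,\e)=O(\sqrt N\log(N/\e))$.
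\end{remark}

\section{Preliminary results}\label{sec:prelim}

Fix a scheme. A \emph{position after $n$ steps} consists of answers to its first $n$ choices, points $p_0,\dots,p_n$ with affine hull $\cI_n$, and an affine space $\cO_n\supset\cI_n$ of codimension at most $n$. We require that every affine space $\cF$ with
\[
\cI_n\subset\cF\subset\cO_n
\]
gives those answers. Any point $p_0$, with $\cO_0=\R^N$, is a position after no steps. Since the scheme is deterministic, it makes the same next choice, or gives the same output, on all these spaces.

The first lemma shows how to answer a step while keeping a prescribed point inside the outer space.

\begin{lemma}\label{answer}
Take a position after $n$ steps and a point $u\in\cO_n$. Let $(w,c)$ be the next choice of the scheme. Let $Y$ be the space of vectors parallel to $\cO_n$ that are $w$-orthogonal to $c-u$ and to $p_0-u,\dots,p_n-u$; its codimension is at most $2n+2$. Suppose that $\xi,\zeta\in Y$ satisfy
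\begin{equation}\label{thales}
\ip\xi\zeta_w=\|\xi\|_w^2 .
\end{equation}
Then the position extends to one after $n+1$ steps with $p_{n+1}=u+\xi$ and $u+\zeta\in\cO_{n+1}$.
\end{lemma}

\begin{proof}
We have $p_{n+1}\in\cO_n$. Answer with the $w$-orthogonal projection $z$ of $c$ onto $\cI_{n+1}$, and put
\[
\cO_{n+1}:=\{x\in\cO_n:\ \ip{c-z}{x-z}_w=0\}.
\]
This space contains $\cI_{n+1}$. By \eqref{orth}, every affine space between the two gives the answer $z$.

The vector $\zeta-\xi$ is $w$-orthogonal to $c-u$ and to $p_i-u$ for $i\le n$. By \eqref{thales} it is also $w$-orthogonal to $p_{n+1}-u$. Hence it is $w$-orthogonal to $z-u$, and so to $c-z$. Therefore $u+\zeta=p_{n+1}+(\zeta-\xi)\in\cO_{n+1}$.
\end{proof}

We shall need elements of $Y$ that are close to a coordinate vector. The determinant argument below is the usual construction of a volumetric spanner; see \cite{BMV}.

\begin{lemma}\label{spike}
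Let $d,L\ge1$ be integers. Let $Y\subset\R^N$ be a subspace of codimension at most $d$, and let $J$ be a set of more than $2dL$ indices. There are $i\in J$ and a vector $b$ supported in $J\setminus\{i\}$ such that
\[
e_i-b\in Y,\qquad\|b\|_\infty\le1/L,\qquad\|b\|^2\le1/L .
\]
\end{lemma}

\begin{proof}
Write $Y=\{x:\sum_jx_ja_j=0\}$ with $a_j\in\R^d$. We first find $J_1\subset J$ of size $2d$ such that each $a_i$, $i\in J\setminus J_1$, is a combination of $(a_j)_{j\in J_1}$ whose coefficient vector has Euclidean norm at most $1$.

This is trivial if all $a_j$, $j\in J$, vanish. Otherwise work in their span, and choose $J_1$ to maximize the determinant of $M:=\sum_{j\in J_1}a_ja_j^t$. The maximum is positive. Fix $i\in J\setminus J_1$ and put $M':=M+a_ia_i^t$. The $2d+1$ numbers $\ell_j:=a_j^t(M')^{-1}a_j$, $j\in J_1\cup\{i\}$, have sum at most $d$. Removing the term $j$ from $M'$ multiplies its determinant by $1-\ell_j$. By maximality $\ell_i$ is the smallest of these numbers, so $\ell_i<1/2$. Consequently $a_i^tM^{-1}a_i=\ell_i/(1-\ell_i)<1$. The coefficients $a_j^tM^{-1}a_i$, $j\in J_1$, represent $a_i$, and their squares sum to $a_i^tM^{-1}a_i$.

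Repeat the construction on the remaining indices to obtain disjoint sets $J_1,\dots,J_L$. Some index $i$ is left over. Let $b$ be the average of the $L$ coefficient vectors that represent $a_i$. They have disjoint supports, which gives both bounds.
\end{proof}

The next lemma says that a nonnegative vector can make many long moves, although each move must obey constraints that are revealed only at the last moment. Coordinates that stray too far are frozen, as in the discrepancy arguments of \cite{BF,LM}.

\begin{lemma}\label{walk}
Let $T\ge1$ and $h$ be integers with $2\le h\le N/(100T)$, and start with $u=\one$. Suppose that, $T$ times in succession, we are given a set $I$ of at least $N/2$ indices and a subspace $Y$ of codimension at most $2T+3$. These may depend on all earlier choices. Then each time we can add to $u$ a vector $\zeta\in Y$, supported in $I$, with
\[
\|\zeta\|^2\ge\frac{Nh}{256\,T},
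\]
in such a way that $0\le u_j\le h+3/2$ for all $j$ at all times.
\end{lemma}

\begin{proof}
Call $j$ \emph{free} if $|u_j-1|\le1/2$, and put
\[
\Psi(u):=\sum_j\min\{(u_j-1)^2,1\}.
\]
At most $4\Psi(u)$ indices are not free. Each $\zeta$ will be the sum of $r:=\lfloor N/(32hT)\rfloor$ elementary moves. Each move changes only free coordinates and increases $\Psi$ by at most $2h$. Thus $\Psi\le2hrT\le N/16$ throughout, and $I$ always contains at least $N/4$ free indices.

To make a move, apply Lemma \ref{spike} to the free indices in $I$ and the space $Y\cap(u-\one)^\perp$, with $d=6T$ and $L=2h$. This is allowed because $2dL=24hT<N/4$. Add $h(e_i-b)$ to $u$. Coordinate $i$ lands in $[h+\frac12,h+\frac32]$ and is no longer free. Every other coordinate that changes does so by at most $1/2$, and stays in $[0,2]$. Since $\ip{u-\one}b=u_i-1$ before the move, the increase of $\Psi$ is at most
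\[
1-2h\ip{u-\one}b+h^2\|b\|^2\le1+h+\frac h2\le2h .
\]

An index that is not free never changes again. Hence the $r$ indices $i$ used for one $\zeta$ are distinct, and all were free before the first of these moves. At each of them $\zeta_i\ge h-1\ge h/2$. Since $rh\ge N/(64T)$, we obtain $\|\zeta\|^2\ge rh^2/4\ge Nh/(256T)$.
\end{proof}

For a weight $w$ with median $\bar w$, we shall write
\[
I^+:=\{j:w_j\ge\bar w\},\qquad I^-:=\{j:w_j\le\bar w\}.
\]
Both sets have at least $N/2$ elements.

\section{The lower bound}\label{sec:lower}

We show that a scheme with too few steps cannot even estimate the optimal value.

\begin{theorem}\label{lower}
Let $0<\e\le1/2$, and let $T,m$ be integers with
\[
1\le T\le10^{-3}\min\{(N/\e)^{1/3},\sqrt N\},\qquad T<m<N-T .
\]
For every re-weighting scheme with $T$ steps there are two $m\times N$ systems on which it receives the same answers, one with $\opt\le N$ and the other with $\opt\ge(1+2\e)N$. In particular, $T(N,\e)>T$.
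\end{theorem}

\begin{proof}
Put $h_1:=\lfloor N/(100T)\rfloor$ and $h_2:=\min\{h_1,\lfloor1/\e\rfloor\}$. Both are at least $2$, and the assumption on $T$ gives
\begin{equation}\label{hh}
h_1h_2\ge\min\Big\{\frac{N^2}{40000\,T^2},\ \frac N{400\,\e T}\Big\}\ge(1536\,T)^2 .
\end{equation}
We run two copies of Lemma \ref{walk}, one for a vector $u$ with $h=h_1$ and one for a vector $v$ with $h=h_2$. Set $\lambda:=\one-\e v$. At all times $u\ge0$, and $\|\lambda\|_\infty\le1$ because $0\le v_j\le h_2+3/2\le2/\e$. After $n$ steps we shall have
\begin{equation}\label{inv}
u\in\cO_n,\qquad\ip u\one=\ip uv=N,\qquad\ip\lambda{p_i}=(1+2\e)N\quad(0\le i\le n).
\end{equation}
This holds for $n=0$ with $u=v=\one$ and $p_0=\frac{1+2\e}{1-\e}\one$.

Suppose that \eqref{inv} holds for some $n<T$. Let $(w,c)$ be the next choice, and let $Y$ be as in Lemma \ref{answer}. Use Lemma \ref{walk} to choose an increment $\zeta$ for $u$, supported in $I^+$, with
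\[
\zeta\in Y,\qquad\ip\zeta\one=\ip\zeta v=0 .
\]
Then choose an increment $\delta$ for $v$, supported in $I^-$, such that $\rho:=\delta/w$ and $\delta$ satisfy
\[
\rho\in Y,\qquad\ip\rho\lambda=0,\qquad\ip\delta u=\ip\delta\zeta=0 .
\]
Here $u,v,\lambda$ denote the vectors before the increments. Each list has at most $2n+5\le2T+3$ linear conditions, as required. By the choice of supports and \eqref{hh},
\begin{equation}\label{product}
\|\zeta\|_w\|\rho\|_w\ \ge\ \sqrt{\bar w}\,\|\zeta\|\cdot\frac{\|\delta\|}{\sqrt{\bar w}}\ \ge\ \frac{N\sqrt{h_1h_2}}{256\,T}\ \ge\ 6N .
\end{equation}

Define
\[
\xi:=\alpha\zeta-\frac{3N}{\|\rho\|_w^2}\,\rho\ \in Y .
\]
Since $\ip\zeta\rho_w=\ip\zeta\delta=0$, condition \eqref{thales} reads
\[
\alpha(1-\alpha)=\frac{9N^2}{\|\zeta\|_w^2\|\rho\|_w^2}.
\]
The right side is at most $1/4$ by \eqref{product}, so there is a real solution $\alpha$. Lemma \ref{answer} now gives a position with $p_{n+1}=u+\xi$ and $u+\zeta\in\cO_{n+1}$.

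We check the rest of \eqref{inv} for $u+\zeta$, $v+\delta$ and $\lambda-\e\delta$. The orthogonality conditions give $\ip{u+\zeta}\one=\ip{u+\zeta}{v+\delta}=N$. For $i\le n$ we have $\ip\delta{p_i}=\ip\rho{p_i-u}_w+\ip\delta u=0$, so the old equations persist. Finally $\ip\lambda u=(1-\e)N$, $\ip\lambda\xi=0$ and $\ip\delta\xi=-3N$. Hence
\[
\ip{\lambda-\e\delta}{u+\xi}=(1-\e)N+3\e N=(1+2\e)N .
\]
This completes the induction.

After $T$ steps, the affine hull of $\cI_T\cup\{u\}$ has dimension at most $T+1$. The space
\[
\cO':=\{z\in\cO_T:\ \ip\lambda z=(1+2\e)N\}
\]
contains $\cI_T$ and has dimension at least $N-T-1$. So there are affine spaces $\cF_1,\cF_2$ of dimension $N-m$ with
\[
\cI_T\cup\{u\}\subset\cF_1\subset\cO_T,\qquad\cI_T\subset\cF_2\subset\cO' .
\]
They give the same answers. The first contains $u$, and $\|u\|_1=N$. Every point of the second has $\ell_1$-norm at least $(1+2\e)N$. If the common output belongs to $\cF_2$, it is therefore not accurate enough for $\cF_1$.
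\end{proof}

Since at least one step is always needed, this proves the left inequality in \eqref{main}.

\section{Sparse recovery under the Null Space Property}\label{sec:sparse}

We now arrange that the hard system satisfies the hypotheses of \cite{DDFG}. In place of a single dual vector, we control the $\ell_1$-norm on the whole span of the points $p_n$.

\begin{theorem}\label{sparse}
For every $0<\gamma<1$ there is $c_\gamma>0$ with the following property. Let $1\le T\le c_\gamma N^{1/3}$, and take any re-weighting scheme with $T$ steps. There are a matrix $\Phi$ with $N$ columns, having the NSP of order $\lfloor c_\gamma N\rfloor$ with constant $\gamma$, and a nonzero $(2T+1)$-sparse vector $x^*$, such that the output $\hat z$ of the scheme for $y=\Phi x^*$ satisfies
\[
\|\hat z-x^*\|_1>\tfrac12\|x^*\|_1 .
\]
The output is not required to solve $\Phi z=y$.
\end{theorem}

\begin{proof}
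We take $c_\gamma\le1/3$, so that $N\ge27T^3$. Put $Q:=11T\sqrt N$.

\medskip\noindent\textbf{The answers.}
Start with $u=0$ and $p_0=\rho_0:=\one$. Suppose that $n<T$ steps have been answered. Let $(w,c)$ be the next choice and $Y$ the space of Lemma \ref{answer}. Apply Lemma \ref{spike} on $I^+$, with $d=2T$ and $L=\lfloor N/(10T)\rfloor$. This gives
\[
\sigma=\pm\sqrt N\,(e_i-b)\in Y,\qquad i\in I^+,\qquad b_i=0,\qquad\|b\|^2\le20T/N ,
\]
with a sign that we fix below.

Consider the vectors in $Y\cap[-1,1]^N$ that are supported in $I^-$, are $w$-orthogonal to $\sigma$, and are orthogonal to all $\rho_j$ and all products $\rho_j\rho_k\rho_l$ with $j,k,l\le n$. They form a section of the cube $[-1,1]^{I^-}$ by at most $5T^3\le N/4$ homogeneous equations. Let $\rho_{n+1}$ be an extreme point of this section. At least $N/4$ of its coordinates equal $\pm1$. Moreover $\|\rho_{n+1}\|_w^2\le\bar wN\le\|\sigma\|_w^2$. The vectors
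\[
\xi:=\sigma+\rho_{n+1},\qquad\zeta:=\theta\sigma,\qquad\text{where }\ \theta:=1+\frac{\|\rho_{n+1}\|_w^2}{\|\sigma\|_w^2}\in[1,2],
\]
satisfy \eqref{thales}. We answer by Lemma \ref{answer} and replace $u$ by $u+\zeta$.

Choose the sign so that the term $\mp\theta\sqrt N\,b$ of $\zeta$ has nonpositive inner product with the sum of the earlier terms of this kind. The sum of these terms then has squared Euclidean norm at most $80T^2$, and so $\ell_1$-norm at most $9T\sqrt N$. The terms $\pm\theta\sqrt Ne_i$ contribute at most $2T\sqrt N$. Thus $\|u\|_1\le Q$ at all times. Also $\|\sigma\|_1\le\sqrt N(1+\sqrt{20T})\le Q$. Hence
\begin{equation}\label{near}
\|p_n-\rho_n\|_1\le2Q,\qquad0\le n\le T .
\end{equation}

\medskip\noindent\textbf{The sparse vector.}
The space $\cO_T$ is defined by at most $T$ equations and contains $u$. It therefore has an $\ell_1$-minimizer $\bar x$ with at most $T$ nonzero entries, and $\|\bar x\|_1\le Q$. There is also a $(T+1)$-sparse vector $g$ parallel to $\cO_T$ with $\|g\|_1=2Q$. The two points $\bar x\pm g\in\cO_T$ are $(2T+1)$-sparse. Their $\ell_1$-norms lie between $Q$ and $3Q$, and their $\ell_1$-distance is $4Q$.

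For either choice $x^*=\bar x\pm g$, let $\cF$ be the affine hull of $x^*,p_0,\dots,p_T$. The scheme has the same output $\hat z$ in both cases. For one of them $\|\hat z-x^*\|_1\ge2Q>\frac12\|x^*\|_1$.

\medskip\noindent\textbf{The Null Space Property.}
The space $\cN$ is spanned by the vectors $p_n-x^*$. Let $\eta=\sum_{n=0}^T\alpha_n(p_n-x^*)$ with $\sum\alpha_n^2=1$. Put $S_n:=\sum_{j\le n}\alpha_j\rho_j$, $S_{-1}:=0$ and $S:=S_T$. By \eqref{near},
\[
\|\eta-S\|_1\le5Q\sqrt{T+1}\le78\,c_\gamma^{3/2}N .
\]
The $\rho_n$ are orthogonal, so $\|S_n\|^2\le N$ and $\|S\|^2\ge N/4$. Since $\rho_n$ is orthogonal to $S_{n-1}^3$ and $\|\rho_n\|_\infty\le1$,
\[
\|S_n\|_4^4-\|S_{n-1}\|_4^4\le6\alpha_n^2N+4|\alpha_n|^3N+\alpha_n^4N\le11\alpha_n^2N .
\]
Thus $\|S\|_4^4\le11N$, and H\"older's inequality gives $\|S\|_1\ge\|S\|^3/\|S\|_4^2\ge N/27$. If $\#J\le c_\gamma N$, then $\|S_J\|_1\le\sqrt{c_\gamma}\,N$. Therefore
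\[
\|\eta_J\|_1\le(c_\gamma^{1/2}+78c_\gamma^{3/2})N,\qquad\|\eta\|_1\ge(\tfrac1{27}-78c_\gamma^{3/2})N .
\]
For small $c_\gamma$ we get $\eta\ne0$ and $\|\eta_J\|_1\le\frac\gamma2\|\eta\|_1$, which implies \eqref{nsp}. In particular $\dim\cN=T+1$ for both choices of $x^*$. Any $\Phi$ with null space $\cN$ completes the proof.
\end{proof}

\begin{remark}
The first IRLS iterate satisfies $\|z^0-x^*\|_1\le\sqrt N\|x^*\|_1$. Suppose that the iterates $z^n$ of some rule obey $\|z^n-x^*\|_1\le N^{O(1)}q^n\|z^0-x^*\|_1$ under the NSP. Theorem \ref{sparse} then forces $1-q=O(N^{-1/3}\log N)$. The exponent $1/3$ in the theorem is sharp. Indeed, by \cite[Lemma 4.2]{DDFG}, any $z\in\cF$ with $\|z\|_1\le(1+\e)\|x^*\|_1$ has relative error at most $\e\frac{1+\gamma}{1-\gamma}$, and we may use \eqref{main} with a fixed $\e$.
\end{remark}

\begin{remark}
The matrix just constructed is almost square, but this is inessential. Append a diagonal block of size $N\times CN$ that has the NSP of order proportional to $N$, such as a typical Gaussian matrix, and give it zero data. Problem \eqref{step} splits over the two blocks, and \eqref{nsp} passes to direct sums. The theorem thus also holds with an arbitrarily small fixed ratio of rows to columns, with $c_\gamma$ depending on that ratio.
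\end{remark}

\section{A scheme that attains the lower bound}\label{sec:upper}

In \S\ref{sec:lower}, the moves of the dual vector were limited by the bound $v_j\le2/\e$. An algorithm can exploit the same bound. While the duality gap is halved, the relative change of the dual slacks has $\ell_1$-norm $O(N)$ and $\ell_\infty$-norm $O(1/\e)$. Its Euclidean norm is then $O(\sqrt{N/\e})$. We first show that a distance $R$ can be crossed in about $R^{2/3}$ steps.

\subsection{Minimization of a separable function}

The bound $R^{2/3}$ is due to Carmon et al.\ \cite{Ball}. We give a short proof in order to make clear that only steps \eqref{step} are used. It combines the accelerated proximal method of \cite{Gul,MS} with Doikov's regularization by the norm of the gradient \cite{Doi}.

Let $\cA\subset\R^M$ be an affine space over which a quadratic with positive diagonal Hessian can be minimized in one step. Let
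\[
f(t)=\text{(an affine function of $t$)}+\sum_j\psi(t_j),
\]
where $\psi\in C^2(\R)$, $0<\psi''\le H$ with $H\ge1$, and $\log\psi''$ is $2$-Lipschitz. Gradients are taken within $\cA$, so each costs one step.

\begin{lemma}\label{prox}
Let $a\in\cA$, $\kappa>0$ and $F:=f+\frac\kappa2\|\cdot-a\|^2$. Let $p$ minimize $F$ on $\cA$, and put $D:=\|p-a\|$. A point $q\in\cA$ with $\|\nabla F(q)\|\le\kappa$ can be found in $O(\nu\log\nu)$ steps, where $\nu:=2+D^2+\log(1+H/\kappa)$.
\end{lemma}

\begin{proof}
First consider a function $f+\frac{\kappa'}2\|\cdot-a'\|^2$ at a point $t$ where its gradient has norm $g\le\kappa'/8$. The Newton increment $\Delta$ satisfies
\[
\sum_j\psi''(t_j)\Delta_j^2+\kappa'\|\Delta\|^2\le g\|\Delta\|,
\]
so $\|\Delta\|\le1/8$. The new gradient is the orthogonal projection of the vector with entries $\psi'(t_j+\Delta_j)-\psi'(t_j)-\psi''(t_j)\Delta_j$. These are at most $2\psi''(t_j)\Delta_j^2$ in absolute value. The new gradient therefore has norm at most $2g\|\Delta\|\le g/4$.

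Now let $q_0:=a$ and $g_k:=\|\nabla F(q_k)\|$. As long as $g_k>\kappa$, obtain $q_{k+1}$ from $q_k$ by $\lceil\log_2(k+2)\rceil$ Newton iterations for $F+4g_k\|\cdot-q_k\|^2$. The first paragraph applies with $\kappa'=\kappa+8g_k$ and gives
\[
\Big\|q_{k+1}-q_k+\frac{\nabla F(q_{k+1})}{8g_k}\Big\|\le\frac1{8(k+2)^2}.
\]
By convexity $\ip{\nabla F(q_{k+1})}{q_{k+1}-p}\ge0$. Hence
\[
\|q_{k+1}-p\|^2+\Big(\frac{g_{k+1}}{8g_k}\Big)^2\le\Big(\|q_k-p\|+\frac1{8(k+2)^2}\Big)^2 .
\]
The square root of $\|q_k-p\|^2+\sum_{j<k}(g_{j+1}/8g_j)^2$ thus increases by at most $1/(8(k+2)^2)$ at stage $k$, and never exceeds $D+1$. The inequality of arithmetic and geometric means yields
\[
g_k\le g_0\big(64(D+1)^2/k\big)^{k/2}.
\]
This is at most $2^{-k}g_0$ once $k\ge256(D+1)^2$. Since $g_0\le(H+\kappa)D$, the process stops after $O(\nu)$ stages.
\end{proof}

\begin{prop}\label{accel}
Let $t^*$ minimize $f$ on $\cA$. Suppose that we are given $t^0\in\cA$ and $R\ge3$ with $\|t^0-t^*\|\le R$. For $0<\beta\le1$, a point $t\in\cA$ with $f(t)-f(t^*)\le\beta$ can be found in $O(R^{2/3}\Gamma^3)$ steps, where $\Gamma:=\log(2HR/\beta)$.
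\end{prop}

\begin{proof}
Put $\theta:=R^{-2/3}\le1/2$ and
\[
A_k:=H^{-1}(1-\theta)^{-k},\qquad\kappa_k:=(\theta^2A_{k+1})^{-1},\qquad n:=\lceil4\Gamma/\theta\rceil\le5\Gamma/\theta .
\]
Let $v^0:=t^0$. For $k<n$ set $a^k:=(1-\theta)t^k+\theta v^k$, and let $t^{k+1}$ be given by Lemma \ref{prox} with $a=a^k$ and $\kappa=\kappa_k$. Then put
\[
g^k:=\nabla f(t^{k+1}),\qquad d^k:=t^{k+1}-a^k,\qquad v^{k+1}:=v^k-\theta A_{k+1}g^k .
\]
The conclusion of the lemma says that $\|d^k+g^k/\kappa_k\|\le1$.

Let $E_k:=A_k(f(t^k)-f(t^*))+\frac12\|v^k-t^*\|^2$, so that $E_0\le R^2$. Since $A_{k+1}-A_k=\theta A_{k+1}$, convexity gives
\[
A_{k+1}\big(f(t^{k+1})-f(t^*)\big)-A_k\big(f(t^k)-f(t^*)\big)\le A_{k+1}\ip{g^k}{d^k}+\theta A_{k+1}\ip{g^k}{v^k-t^*}.
\]
Adding the change in $\frac12\|v^k-t^*\|^2$, we find
\[
E_{k+1}-E_k\le\frac{\|d^k+g^k/\kappa_k\|^2-\|d^k\|^2}{2\theta^2}\le\frac{1-\|d^k\|^2}{2\theta^2}.
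\]
Sum over $k$ and use $R^2=\theta^{-3}$. The result is
\[
E_n\le4R^2\Gamma,\qquad\sum_{k<n}\|d^k\|^2\le2n .
\]
The first bound gives $f(t^n)-f(t^*)\le4R^2\Gamma He^{-4\Gamma}\le\beta$.

By strong convexity, the distance $D$ in the $k$-th use of Lemma \ref{prox} is at most $\|d^k\|+1$. Also $H/\kappa_k\le(1-\theta)^{-n}\le e^{10\Gamma}$. The numbers $\nu$ in these uses therefore have sum $O(n\Gamma)$, and each has logarithm $O(\Gamma)$. The total number of steps is $O(n\Gamma^2)$.
\end{proof}

\subsection{The algorithm and its convergence}

Put $\Lambda:=16\log(34N)$, with the natural logarithm. Let $\psi$ be a primitive of $-\chi$, where
\[
\chi(t):=\begin{cases}1/t,&t\ge1,\\ e^{1-t},&-\Lambda\le t\le1,\\ e^{1+\Lambda}(1-\Lambda-t),&t\le-\Lambda .\end{cases}
\]
Thus $\psi$ is the logarithmic barrier, continued to the whole line. It satisfies the assumptions above with $H=e^{1+\Lambda}$. We shall also use that $\psi''$ is nonincreasing, that $\log\chi$ is $1$-Lipschitz, and that
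\begin{equation}\label{chi}
t\chi(t)\le1\le\chi(t)\max\{t,1\}\qquad(t\in\R).
\end{equation}

\begin{alg}\label{algo}
Compute $z^0$, and output it if it is zero. Otherwise set $\lambda:=0$ and $G:=2\|z^0\|_1$. Repeat the following phase until $G\le\frac\e2\val(\lambda)$.
\begin{enumerate}
\item[(i)] Put $\mu:=G/(32N)$ and $\tau:=s(\lambda)/\Lambda$. For $\omega\in\cN^\perp$ write $t=s(\omega)/\tau$. On the affine space $\cA$ of these vectors $t$, define
\[
f(t):=-\val(\omega)/\mu+\sum_{j=1}^{2N}\psi(t_j).
\]
\item[(ii)] Apply Proposition \ref{accel} with $t^0=\Lambda\one$, $R=60\Lambda\sqrt{N/\e}$ and $\beta=(\e^2/(4000\Lambda))^2$. Call the result $\tilde t=s(\tilde\omega)/\tau$.
\item[(iii)] Replace $\lambda$ by $(1-\frac\e{30})(\frac78\tilde\omega+\frac18\lambda)$, and $G$ by $G/2$.
\end{enumerate}
With the data of the last phase, put $\tilde x_j:=\mu\chi(\tilde t_j)/\tau_j$ and $w:=1/(\tilde x^++\tilde x^-)$. Output $z(w,0)$.
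\end{alg}

A diagonal quadratic in $t$ is a diagonal quadratic in $\omega$. By Lemma \ref{dualstep}, the algorithm is therefore a re-weighting scheme.

\begin{theorem}\label{upper}
For $N\ge2$ and $0<\e\le1/2$, Algorithm \ref{algo} stops after $O\big((N/\e)^{1/3}\log^5(N/\e)\big)$ steps. Its output $z\in\cF$ satisfies $\|z\|_1\le(1+\e)\opt$.
\end{theorem}

\begin{proof}
We show by induction that, before and after each phase, $s:=s(\lambda)$ and some $x\in X$ satisfy
\begin{equation}\label{central}
s_j\ge\frac\e{30},\qquad x_js_j\ge\frac G{32N}\quad(1\le j\le2N),\qquad\ip xs\le G .
\end{equation}
The vector $x$ is used only in the analysis. Initially we may take $x=(z^0_+,z^0_-)+\frac G{4N}\one$.

Consider a phase that starts with \eqref{central}. By \eqref{gap}, $\opt\le\val(\lambda)+G$. The stopping test has not been met, so
\begin{equation}\label{notyet}
\e\opt\le3G .
\end{equation}

\medskip\noindent\textbf{Location of the minimizer.}
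The function $\psi$ grows quadratically at $-\infty$ and decreases only logarithmically at $+\infty$. Since the slacks come in pairs $1\mp\omega_i$, the function $f$ has a minimizer $t^*=s^*/\tau$ on $\cA$. Its optimality condition says that the positive vector with entries
\[
x_j^*:=\mu\chi(t_j^*)/\tau_j
\]
belongs to $X$. By \eqref{gap}, $\ip{x^*}s+\ip x{s^*}=\ip{x^*}{s^*}+\ip xs$. Put $\pi_j:=x_js_j/\mu$, so that $\pi_j\ge1$ and $\sum\pi_j\le32N$. Dividing the identity by $\mu$ and using \eqref{chi}, we obtain
\begin{equation}\label{key}
\Lambda\sum_j\chi(t_j^*)+\frac1\Lambda\sum_j\pi_jt_j^*\le34N .
\end{equation}

Suppose that $\min_jt_j^*=-r<0$. Then \eqref{key} gives $\chi(-r)\le34N(1+r/\Lambda)$. The quotient $\chi(-r)/(1+r/\Lambda)$ increases with $r$, and it exceeds $34N$ at $r=\Lambda/16$. Hence $t_j^*\ge-\Lambda/16$ for all $j$. The negative terms of $\sum\pi_jt_j^*$ thus total at most $2N\Lambda$ in absolute value, and \eqref{key} yields
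\begin{equation}\label{sums}
\Lambda\sum_j\chi(t_j^*)\le36N,\qquad\sum_j\max\{t_j^*,0\}\le36N\Lambda .
\end{equation}
Moreover $s_j^*\ge-s_j/16\ge-1/8$. Paired slacks sum to $2$, so $s_j^*\le3$ and $t_j^*\le90\Lambda/\e$. It follows that
\[
\|t^*-t^0\|^2\le\|t^*-t^0\|_1\,\|t^*-t^0\|_\infty\le40N\Lambda\cdot\frac{90\Lambda}\e=R^2 .
\]

Proposition \ref{accel} therefore applies. By the optimality of $t^*$,
\[
\sum_j\big[\psi(\tilde t_j)-\psi(t_j^*)-\psi'(t_j^*)(\tilde t_j-t_j^*)\big]=f(\tilde t)-f(t^*)\le\beta .
\]
All terms are nonnegative, and $\psi''(t_j^*)\ge(\e/(90\Lambda))^2$. A term with $|\tilde t_j-t_j^*|>\e/8$ would be at least $\frac12e^{-2}(\e/8)^2(\e/(90\Lambda))^2>\beta$. Hence
\begin{equation}\label{close}
\|\tilde t-t^*\|_\infty\le\e/8 .
\end{equation}

\medskip\noindent\textbf{The induction step.}
Let $\lambda':=\frac78\tilde\omega+\frac18\lambda$ and $t':=s(\lambda')/\tau=\frac78\tilde t+\frac\Lambda8\one$. From \eqref{close}, $t_j^*\ge-\Lambda/16$ and $\Lambda\ge56$ we get $t_j'\ge\frac78\max\{t_j^*,1\}$. Thus $s(\lambda')>0$. By \eqref{chi} and \eqref{sums},
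\[
x_j^*s_j(\lambda')=\mu\chi(t_j^*)t_j'\ge\frac78\mu,\qquad
\ip{x^*}{s(\lambda')}\le\mu\Big(\frac74N+\frac{36N}\Lambda+\frac{36N}8\Big)\le\frac7{32}G .
\]
Multiplication of $\lambda'$ by $1-\e/30$ changes its slack to $(1-\frac\e{30})s(\lambda')+\frac\e{30}\one$. Every slack is then at least $\e/30$, and every product with $x_j^*$ is at least $\mu/2$. By \eqref{gap} and \eqref{notyet}, the gap increases by
\[
\frac\e{30}\val(\lambda')\le\frac\e{30}\opt\le\frac G{10}.
\]
So \eqref{central} holds for the new $\lambda$, with $x^*$ in place of $x$ and $G/2$ in place of $G$.

\medskip\noindent\textbf{The output.}
At termination, the vector $x^*$ of the last phase satisfies $\sum_jx_j^*\le\val(\lambda)+G\le(1+\frac\e2)\opt$. By \eqref{close}, each $\tilde x_j$ is within a factor $e^{\e/8}$ of $x_j^*$. Compare $z=z(w,0)$ with $(x^*)^+-(x^*)^-\in\cF$. The Cauchy--Schwarz inequality gives
\[
\|z\|_1^2\le\|z\|_w^2\sum_i\frac1{w_i}\le\|(x^*)^+-(x^*)^-\|_w^2\sum_j\tilde x_j\le e^{\e/4}\Big(\sum_jx_j^*\Big)^2 .
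\]
Hence $\|z\|_1\le e^{\e/8}(1+\frac\e2)\opt\le(1+\e)\opt$.

Initially $G\le2\sqrt N\opt$. Since $\val(\lambda)\ge\opt-G$, the stopping test is met once $G\le\e\opt/4$. There are thus $O(\log(N/\e))$ phases. Each takes $O(R^{2/3}\log^3(N/\e))$ steps, and $R^{2/3}=O((N/\e)^{1/3}\log N)$.
\end{proof}

\section{Concluding remarks}

The lower bounds concern the model of Definition \ref{scheme}. They count solved systems, so that several right-hand sides with one matrix count as several steps. They do not limit algorithms that use the entries of $\Phi$ in other ways. The matrices in Theorem \ref{sparse} satisfy the NSP, but we do not claim that they satisfy a restricted isometry condition.

The proofs also use that the scheme is deterministic. Randomized estimates of leverage scores allow $\sqrt N$ to be replaced by $\sqrt m$, up to logarithms \cite{LS}. We do not know whether randomization can lower the exponents in \eqref{main} when $m$ and $N-m$ are both proportional to $N$. Finally, our lower bound stops growing at $\e=N^{-1/2}$, and it remains open whether the factor $\log(1/\e)$ in the path-following bound is necessary.

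\end{document}
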